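\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}

\newtheorem{main-theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Id}{\mathrm{Id}}

\title[The Beurling and Morgan principles with potentials]{The Beurling and Morgan uncertainty principles for Schr\"odinger evolutions with unbounded potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A non-zero solution of the Schr\"odinger equation cannot decay too fast at two different times. With a time-dependent potential, the optimal form of this principle was known for Gaussian decay and bounded potentials, by the work of Escauriaza, Kenig, Ponce and Vega. We prove a version of Beurling's theorem, which allows any decay profile, and we find the optimal constant in Morgan's theorem. The potentials may be complex and unbounded, and may lie in scale-invariant mixed-norm spaces.

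The optimal constant is $\sin(\pi/p)$. For $p \neq 2$ it is strictly larger than the constant of the free evolution, and the examples that show this have smooth real potentials. The proof places the Strichartz and smoothing inequalities of Caro and Ruiz for the conjugated Schr\"odinger operator in a family that is holomorphic in a half-plane.
\end{abstract}

\maketitle

\section{Introduction}

A wave function that evolves in an electric potential $V = V(t,x)$ during the time interval $[0,T]$ satisfies
\begin{equation}\label{eq:Schrodinger}
i\partial_t u = -\Delta u + Vu \quad \text{in } \Sigma = (0,T) \times \R^n.
\end{equation}
This paper asks how fast a non-zero solution can decay at both $t = 0$ and $t = T$.

If $V = 0$, the final state is the Fourier transform of the initial one, up to a dilation, a constant and unimodular factors. Hence the classical uncertainty principles answer the question. Let $1 < p \leq 2$, let $p'$ be its conjugate exponent, and suppose that
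\begin{equation}\label{cond:Morgan_isotropic}
e^{(\alpha|x|)^{p'}/p'} u(0) \in L^2(\R^n), \qquad e^{(\beta|x|)^{p}/p} u(T) \in L^2(\R^n).
\end{equation}
Then $u = 0$ provided that $2T\alpha\beta > |\cos(p\pi/2)|^{1/p}$. This is Hardy's theorem \cite{Hardy} for $p = 2$, and Morgan's theorem \cite{Morgan,BDJ} for $p < 2$. Beurling's theorem \cite{Hormander,BDJ} prescribes no profile: $u = 0$ whenever $|u(0,x)||u(T,y)|e^{|x||y|/(2T)}$ is integrable on $\R^n \times \R^n$.

Escauriaza, Kenig, Ponce and Vega extended Hardy's theorem to \eqref{eq:Schrodinger} in \cite{EKPV08}, and reached the optimal condition $2T\alpha\beta > 1$ in \cite{EKPV10}. Their result covers bounded potentials such that
\begin{equation}\label{cond:EKPV}
\lim_{R \to \infty} \int_0^T \| V(t) \|_{L^\infty(\{|x| > R\})} \, \dd t = 0.
\end{equation}
In \cite{EKPV11} they proved a theorem of Morgan type for these potentials, assuming that $T\alpha\beta$ exceeds a constant depending on $p$. That argument does not identify the best constant. As far as we know, the best constant, and the validity of a theorem of Beurling type, have remained open. See the surveys \cite{EKPV12,FBM} for the background.

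Our goal is to settle both questions, in a class that also contains unbounded potentials. We first fix some notation. Let $n \geq 1$, and take $(a,b) \in [1,\infty] \times (1,\infty]$ with $2/a + n/b = 2$. Define $(q,r)$ by $1/a = 1 - 2/q$ and $1/b = 1 - 2/r$. This is an admissible Strichartz pair with $r < \infty$. Writing $L^qL^r$ for $L^q((0,T);L^r(\R^n))$, we set
\[
X = L^1L^2 + L^{q'}L^{r'}, \quad X^\star = C([0,T];L^2(\R^n)) \cap L^qL^r, \quad Y = L^1L^\infty + L^aL^b,
\]
with the usual norms of sums and intersections. H\"older's inequality gives $\|Vu\|_X \leq \|V\|_Y \|u\|_{X^\star}$. A \emph{solution} is a function $u \in X^\star$ that satisfies \eqref{eq:Schrodinger} in the sense of distributions.

We call a complex potential $V$ \emph{admissible} if, for every $\varepsilon > 0$, one can write
\begin{equation}\label{id:splitting}
V = V^\sharp + V^\flat, \qquad \|V^\flat\|_Y \leq \varepsilon,
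\end{equation}
with $V^\sharp$ bounded and supported in a slab $\{|x_n| \leq R\}$. Both $R$ and the bound may depend on $\varepsilon$. Truncation shows that the following potentials are admissible:
\begin{itemize}
\item the bounded ones satisfying \eqref{cond:EKPV}, with $(a,b) = (1,\infty)$;
\item all those in $L^aL^b$, if $a$ and $b$ are finite;
\item all those in $C([0,T];L^{n/2}(\R^n))$, if $n \geq 3$ and $a = \infty$;
\item the Coulomb potential, if $n \geq 2$ and $n/2 < b < n$.
\end{itemize}
A potential dominated pointwise by an admissible one is admissible. By rotation, the variable $x_n$ can be replaced everywhere by any other direction.

\begin{main-theorem}\label{th:Beurling}
Let $V$ be admissible and let $u$ be a solution. If
\[
\int_{\R^n \times \R^n} |u(0,x)|^2 |u(T,y)|^2 e^{\kappa |x_n||y_n|/T} \, \dd(x,y) < \infty
\]
for some $\kappa > 1$, then $u = 0$.
\end{main-theorem}

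\begin{main-theorem}\label{th:Morgan}
Let $V$ be admissible and let $u$ be a solution. Let $1 < p \leq 2$ and $\alpha, \beta > 0$, and assume that
\[
\int_{x_n > 0} \Big( e^{2(\alpha x_n)^{p'}/p'} |u(0,x)|^2 + e^{2(\beta x_n)^{p}/p} |u(T,x)|^2 \Big) \, \dd x < \infty.
\]
If $2T\alpha\beta > \sin(\pi/p)$, then $u = 0$.
\end{main-theorem}

The next statement is the limiting case $p = 1$.

\begin{main-theorem}\label{th:support}
Let $V$ be admissible and let $u$ be a solution. If $u(0)$ vanishes on a half-space $\{x_n > R\}$ and $e^{\delta x_n} u(T) \in L^2(\R^n)$ for some $\delta > 0$, then $u = 0$.
\end{main-theorem}

The two times can be exchanged, because $\overline{u(T-t)}$ is a solution for the admissible potential $\overline{V(T-t)}$.

For $p = 2$, Theorem \ref{th:Morgan} extends the result of \cite{EKPV10} under \eqref{cond:EKPV} to unbounded potentials. It also requires decay in only one direction and on only one side. Theorem \ref{th:support} should be compared with the results of Kenig, Ponce and Vega \cite{KPV} and of Ionescu and Kenig \cite{IK04,IK06}, where the support is restricted at both times. From \cite{EKPV11} one obtains the case of a compactly supported $u(0)$ and a final state that decays like $e^{-|x|^{1+\varepsilon}}$.

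The theorems apply to the difference of two solutions $u_1$ and $u_2$ of $i\partial_t u + \Delta u = \pm|u|^\gamma u$ at critical regularity. Indeed, $u_1 - u_2$ solves \eqref{eq:Schrodinger} with $|V| \lesssim |u_1|^\gamma + |u_2|^\gamma$. This $V$ is admissible if $\gamma = 4/n$ and $u_j \in C([0,T];L^2) \cap L^{2(n+2)/n}(\Sigma)$. It is also admissible if $n \geq 3$, $\gamma = 4/(n-2)$ and $u_j \in C([0,T];H^1)$.

Hardy's theorem is known in other situations too: for real, bounded, time-independent potentials without decay \cite{EKPV10}, and for certain magnetic potentials \cite{BFGRV,CF}. See \cite{HW} for a magnetic theorem of Morgan type and \cite{MSZ} for curved spaces. We do not treat those settings.

\subsection{General scheme of the proofs}
The key idea comes from the work of Caro and Ruiz \cite{CR} on the initial-to-final-state inverse problem. They invert the Schr\"odinger operator conjugated by an exponential, and prove two kinds of bounds for the inverse. The first are Strichartz inequalities that do not depend on the exponent. The second is a smoothing inequality that improves as the exponent grows. They then split the potential as in \eqref{id:splitting} and apply one bound to each part. Following Lavine and Nachman, this makes the Birman--Schwinger operator small without any restriction on the size of $V$. Related Carleman inequalities with linear weights appear in \cite{KS,KPV,IK04}.

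We apply this idea to the exponentials $e^{izx_n - iz^2t}$, for all $z = \lambda + i\nu$ in the upper half-plane. The inverse is then a holomorphic function of $z$. Set
\[
M_t(\nu) = \| e^{\nu x_n} u(t) \|_{L^2(\R^n)}.
\]
To a non-zero solution we attach a non-zero holomorphic function $F$ such that
\[
|F(\lambda + i\nu)| \leq C \min\big( M_0(\nu), \, M_T(\nu) e^{-2T\lambda\nu} \big).
\]
The potential affects only the constant and the domain of $F$. The theorems then follow from an estimate of harmonic measure.

For $n = 1$, holomorphy in $z$ is familiar from inverse scattering for the KP-I equation \cite{Zhou}. Holomorphic functions built from scattering theory were used in \cite{JLMP,AT} to prove uncertainty principles for discrete evolutions with time-independent potentials. Our last step is related to the minimum modulus theorems of Beurling \cite{Beurling} and Kjellberg \cite{Kjellberg}.

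\subsection{Optimality of the constants}
Nazarov \cite{Nazarov} found the constant $\sin(\pi/p)$ for Fourier pairs that decay only on a half-line. It is strictly larger than Morgan's constant when $1 < p < 2$. With a potential it cannot be lowered, even if the solution decays in every direction.

\begin{main-theorem}\label{th:optimality}
Let $n \geq 1$, $1 < p \leq 2$ and $2T\alpha\beta \leq \sin(\pi/p)$. There exist a smooth real potential $V$ on $[0,T] \times \R^n$, equal to $-(n-1)(n-3)/(4|x|^2)$ outside a ball, and a non-zero smooth solution that satisfies \eqref{cond:Morgan_isotropic}.
\end{main-theorem}

This potential satisfies \eqref{cond:EKPV}, and it has compact support if $n \in \{1,3\}$. Thus Morgan's theorem with its classical constant is false for \eqref{eq:Schrodinger}. For $p = 2$ and $2T\alpha\beta = 1$ we have $|x||y|/T \leq \alpha^2|x|^2 + \beta^2|y|^2$, so Theorem \ref{th:Beurling} fails for $\kappa = 1$. An example for $p = 2$ with a complex potential was given in \cite{EKPV10}.

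\subsection{Contents}
Section \ref{sec:function} constructs $F$, taking for granted the results of the three sections that follow it. Section \ref{sec:boundedness} contains the inequalities for the free operator, Section \ref{sec:BS} adds the potential, and Section \ref{sec:transference} shows that decay at the two end times passes to the times in between. Theorems \ref{th:Beurling}, \ref{th:Morgan} and \ref{th:support} are proved in Section \ref{sec:proofs}, and Theorem \ref{th:optimality} in Section \ref{sec:examples}.

\section{A holomorphic function attached to a solution}\label{sec:function}

\subsection{Preliminary discussion}
Throughout the paper $z = \lambda + i\nu$ with $\lambda \in \R$ and $\nu \geq 0$. Define
\[
e_z(t,x) = e^{izx_n - iz^2t}, \qquad u_z = e_z^{-1}u.
\]
Then $(i\partial_t + \Delta + 2iz\partial_{x_n})u_z = Vu_z$, and
\begin{equation}\label{id:norms}
\|u_z(0)\|_{L^2} = M_0(\nu), \qquad \|u_z(T)\|_{L^2} = M_T(\nu)e^{-2T\lambda\nu}.
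\end{equation}

Let $E_z(t)$ be the Fourier multiplier with symbol $e^{-it(|\xi|^2 + 2z\xi_n)}$, and let $\Pi_\pm$ be the Fourier projection onto $\{\pm\xi_n > 0\}$. The symbol of $E_z(t)$ has modulus $e^{2t\nu\xi_n}$. Hence the conjugated equation can be solved forwards on the range of $\Pi_-$ and backwards on the range of $\Pi_+$. For $t \in [0,T]$ we therefore put
\begin{gather}
A_z^- f(t) = E_z(t)\Pi_- f, \qquad A_z^+ f(t) = E_z(t-T)\Pi_+ f, \notag \\
S_z g(t) = -i\int_0^t E_z(t-s)\Pi_- g(s) \, \dd s + i\int_t^T E_z(t-s)\Pi_+ g(s) \, \dd s. \label{def:Sz}
\end{gather}
For $\lambda = 0$, $S_z$ is the operator that Caro and Ruiz \cite{CR} associate with the vector $-\nu e_n$.

Suppose that $z$ is real. Write Duhamel's formula for $\Pi_- u_z$ from time $0$, and for $\Pi_+ u_z$ from time $T$. Their sum is
\begin{equation}\label{id:representation}
u_z = A_z^- u_z(0) + A_z^+ u_z(T) + S_z(Vu_z).
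\end{equation}

We shall need three facts, all proved later.
\begin{enumerate}
\item[(a)] The operators $A_z^\pm : L^2(\R^n) \to X^\star$ are uniformly bounded, and are holomorphic for $\nu > 0$ (Theorem \ref{th:Strichartz}).
\item[(b)] There is $\Lambda > 0$ such that $\Id - S_zV$ has a uniformly bounded holomorphic inverse on $X^\star$ for $z$ in
\[
\Omega = \{ z : \nu > 0, \ \nu|z| > \Lambda \}
\]
(Proposition \ref{prop:BS}).
\item[(c)] If $M_0(\nu)$ and $M_T(\nu)$ are finite, then $u_z \in X^\star$ and \eqref{id:representation} holds (Proposition \ref{prop:transference}).
\end{enumerate}
The set $\Omega$ is connected. It contains the half-plane $\{\nu \geq \nu_0\}$ for every $\nu_0 > \Lambda^{1/2}$.

\subsection{Construction of the function}

\begin{theorem}\label{th:F}
Let $V$ be admissible, and let $u$ be a solution with $u(0) \neq 0$ and $M_0(\nu) < \infty$ for all $\nu > 0$. There is a holomorphic function $F : \Omega \to \C$, not identically zero, such that
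\begin{equation}\label{in:F}
|F(z)| \leq C \min\big( M_0(\nu), \, M_T(\nu)e^{-2T\lambda\nu} \big) \qquad \forall z \in \Omega.
\end{equation}
Here $M_T(\nu)$ is allowed to be infinite.
\end{theorem}

\begin{proof}
The map $z \mapsto u_z(0) \in L^2(\R^n)$ is holomorphic for $\nu > 0$. By (a) and (b), the function
\[
\mathbf{F}(z) = u_z(0) - \big[ (\Id - S_zV)^{-1} A_z^- u_z(0) \big](0)
\]
is holomorphic from $\Omega$ to $L^2(\R^n)$, and $\|\mathbf{F}(z)\|_{L^2} \leq CM_0(\nu)$.

Suppose that $M_T(\nu) < \infty$. By (c) we can solve \eqref{id:representation} for $u_z$. Evaluating the result at $t = 0$ gives
\[
\mathbf{F}(z) = \big[ (\Id - S_zV)^{-1} A_z^+ u_z(T) \big](0).
\]
With \eqref{id:norms}, this yields $\|\mathbf{F}(z)\|_{L^2} \leq CM_T(\nu)e^{-2T\lambda\nu}$.

It remains to see that $\mathbf{F}$ is not identically zero. Fix $\nu > \Lambda^{1/2}$ and let $f = e^{\nu x_n}u(0)$, so that $u_z(0) = e^{-i\lambda x_n}f$. Since $A_z^- = A_z^-\Pi_-$,
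\[
\|\mathbf{F}(z) - u_z(0)\|_{L^2}^2 \leq C\|\Pi_- u_z(0)\|_{L^2}^2 = C\int_{\xi_n < \lambda} |\widehat{f}(\xi)|^2 \, \dd\xi.
\]
Hence $\|\mathbf{F}(z)\|_{L^2} \to M_0(\nu) > 0$ as $\lambda \to -\infty$. We choose $z_1$ with $\mathbf{F}(z_1) \neq 0$ and set $F(z) = \int_{\R^n} \mathbf{F}(z)\overline{\mathbf{F}(z_1)}$.
\end{proof}

A further transform moves the decay of $F$ to the positive real axis.

\begin{corollary}\label{cor:Gamma}
In the setting of Theorem \ref{th:F}, suppose that $2T = 1$ and that $M_T(\nu) < \infty$ for all $\nu > 0$. Fix $\nu_0 > \Lambda^{1/2}$. There is a function $\Gamma \not\equiv 0$, continuous on $\{\Im w \geq 0\}$ and holomorphic in the interior, such that
\begin{align}
|\Gamma(w)| &\leq CM_0(\Im w) && \text{if } \Im w \geq \nu_0, \label{in:Gamma_up} \\
|\Gamma(w)| &\leq Ce^{\nu_0|w|} && \text{if } 0 \leq \Im w \leq \nu_0, \label{in:Gamma_strip} \\
|\Gamma(s)| &\leq CM_T(\nu)e^{-\nu s} && \text{if } s \in \R \text{ and } \nu \geq \nu_0. \label{in:Gamma_axis}
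\end{align}
\end{corollary}

\begin{proof}
For $w = w_1 + iw_2$ with $w_2 \geq 0$, and for $\nu \geq \max(\nu_0, w_2)$, define
\[
\Gamma(w) = \int_{\Im z = \nu} F(z) z^{-2} e^{-i(z-w)^2/2} \, \dd z.
\]
The exponential has modulus $e^{(\lambda - w_1)(\nu - w_2)}$. Take the geometric mean of the two bounds in \eqref{in:F}, with weights $w_2/\nu$ and $1 - w_2/\nu$. It shows that the integrand is bounded by
\[
C|z|^{-2} M_0(\nu)^{w_2/\nu} M_T(\nu)^{1 - w_2/\nu} e^{-w_1(\nu - w_2)}.
\]
The functions $M_0$ and $M_T$ are locally bounded. Hence the integral converges, and by Cauchy's theorem it does not depend on $\nu$. Continuity and holomorphy follow by dominated convergence. The choices $\nu = w_2$, $\nu = \nu_0$ and $w_2 = 0$ give the three inequalities.

For real $s$, $e^{is^2/2 + \nu_0 s}\Gamma(s)$ is a constant multiple of the inverse Fourier transform of the integrable function $\lambda \mapsto F(z)z^{-2}e^{-iz^2/2}$, where $z = \lambda + i\nu_0$. That function is not zero, so $\Gamma \not\equiv 0$.
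\end{proof}

\section{Boundedness properties of $S_z$}\label{sec:boundedness}

We need the two inequalities of \cite{CR} in the whole half-plane, together with their dependence on $z$.

\begin{theorem}\label{th:Strichartz}
There is a constant $C_0$, depending only on $n$ and $(q,r)$, such that
\[
\|A_z^\pm f\|_{X^\star} \leq C_0\|f\|_{L^2}, \qquad \|S_z g\|_{X^\star} \leq C_0\|g\|_X
\]
whenever $\nu \geq 0$. These operators are strongly continuous in $z$ for $\nu \geq 0$, and holomorphic in the operator norm for $\nu > 0$.
\end{theorem}

\begin{theorem}\label{th:gain}
Let $\mathbf{1}_R$ be the characteristic function of $\{|x_n| \leq R\}$. For $\nu > 0$,
\[
\|\mathbf{1}_R S_z(\mathbf{1}_R g)\|_{L^2(\Sigma)} \leq \frac{6R}{(\nu|z|)^{1/2}} \|g\|_{L^2(\Sigma)}.
\]
\end{theorem}

\subsection{Proof of Theorem \ref{th:Strichartz}}
We use the classical Strichartz inequalities, including the endpoint \cite{KT}. They state that $f \mapsto e^{it\Delta}f$ is bounded from $L^2(\R^n)$ to $X^\star$, and that the maps
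\[
g \mapsto \int_0^t e^{i(t-s)\Delta}g(s) \, \dd s, \qquad g \mapsto \int_t^T e^{i(t-s)\Delta}g(s) \, \dd s
\]
are bounded from $X$ to $X^\star$. The constants do not depend on $T$. Moreover, $\Pi_\pm$ are bounded on $X$ by the theorem of M.~Riesz, since $1 < r' \leq 2$.

Let $\sigma$ be real. Then $|e_\sigma| = 1$ and
\[
E_\sigma(t-s) = e_\sigma(t)^{-1} e^{i(t-s)\Delta} e_\sigma(s).
\]
Multiplication by $e_\sigma^{\pm1}$ is an isometry of $L^2(\R^n)$, $X$ and $X^\star$, and it is strongly continuous in $\sigma$. This proves the bounds and the strong continuity on the real axis.

Now let $\nu > 0$, and let $P_z(\sigma) = \pi^{-1}\nu/((\sigma - \lambda)^2 + \nu^2)$ be the Poisson kernel. If $t\xi_n \leq 0$, the function $z \mapsto e^{-2itz\xi_n}$ is bounded and holomorphic in the upper half-plane. It is therefore the Poisson integral of its boundary values. The definitions of $A_z^\pm$ and $S_z$ involve the symbol of $E_z(t)$ only where $t\xi_n \leq 0$. Consequently
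\[
A_z^\pm f = \int_\R A_\sigma^\pm f \, P_z(\sigma) \, \dd\sigma, \qquad S_z g = \int_\R S_\sigma g \, P_z(\sigma) \, \dd\sigma,
\]
first for test functions and then, by density, in general.

These are Poisson integrals of bounded continuous functions with values in $X^\star$. Hence they satisfy the same bounds, and they are continuous up to the real axis. The map $z \mapsto P_z \in L^1(\R)$ is smooth, so the operators are smooth in norm for $\nu > 0$. They satisfy the Cauchy--Riemann equations because their symbols do. \qed

\subsection{Proof of Theorem \ref{th:gain}}
We follow the argument given in \cite{CR} for $\lambda = 0$. Let $g \in C_c^\infty(\Sigma)$. If the integrals in \eqref{def:Sz} are taken over $s < t$ and $s > t$, then $S_z g$ is defined for every real $t$. For $\xi_n \neq 0$, the resulting convolution kernel is integrable in time, and its multiplier is $1/p_z$ with
\[
p_z(\tau,\xi) = -\tau - |\xi|^2 - 2z\xi_n.
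\]
The integral of $|\widehat{g}/p_z|$ in $\tau$ decays rapidly in $\xi$, and has at most a logarithmic singularity at $\xi_n = 0$. So $\widehat{g}/p_z$ is integrable, and Fubini's theorem applies. Write $x = (x',x_n)$, and denote the Fourier transform in $(t,x')$ by a tilde. For $\sigma = -\tau - |\xi'|^2 \neq 0$ we get
\[
\widetilde{S_z g}(\tau,\xi',x_n) = \int_\R K_\sigma(x_n - y) \, \widetilde{g}(\tau,\xi',y) \, \dd y, \qquad K_\sigma(y) = \frac{1}{2\pi}\int_\R \frac{e^{iy\eta} \, \dd\eta}{\sigma - \eta^2 - 2z\eta}.
\]

We claim that $|K_\sigma| \leq 3(\nu|z|)^{-1/2}$. The roots of the denominator are $-z \pm \mu$, where $\mu^2 = z^2 + \sigma$. They are not real, because $\sigma \neq 0$. If $\mu \neq 0$, close the contour in the half-plane where $|e^{iy\eta}| \leq 1$. Each enclosed residue has modulus at most $1/(2|\mu|)$, so $|K_\sigma| \leq 1/|\mu|$. If $|\mu| \leq \nu/2$, both roots are at distance at least $\nu/2$ from the real axis, and the Cauchy--Schwarz inequality gives $|K_\sigma| \leq 1/\nu$.

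Thus $|K_\sigma| \leq 2/\nu$ in all cases, which proves the claim when $|\lambda| \leq \nu$. When $|\lambda| \geq \nu$, the claim follows from $|\mu|^2 \geq |\Im z^2| = 2|\lambda|\nu \geq \nu|z|$.

Plancherel's identity and Minkowski's inequality now give
\[
\sup_{x_n \in \R} \|S_z g(\cdot,x_n)\|_{L^2(\R \times \R^{n-1})} \leq \frac{3}{(\nu|z|)^{1/2}} \int_\R \|g(\cdot,y)\|_{L^2(\R \times \R^{n-1})} \, \dd y.
\]
The theorem follows from the Cauchy--Schwarz inequality on $[-R,R]$ and density. \qed

\section{Bounds for the Birman--Schwinger operator}\label{sec:BS}

The next argument is the splitting of \cite{CR}, arranged so that it takes place in $X^\star$.

\begin{proposition}\label{prop:BS}
Let $V$ be admissible. There is $\Lambda > 0$ such that $\Id - S_zV$ is invertible on $X^\star$ for every $z \in \Omega$. The inverse is holomorphic in $z$, and its norm is at most $2(1 + C_0\|V\|_Y)$.
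\end{proposition}

\begin{proof}
Split $V$ as in \eqref{id:splitting} and write
\[
(S_zV)^2 = S_zV^\sharp S_zV^\sharp + S_zV^\sharp S_zV^\flat + S_zV^\flat S_zV.
\]
We have $\|V^\sharp\|_Y \leq \|V\|_Y + \varepsilon$. By Theorem \ref{th:Strichartz}, the last two terms together have norm at most $C_0^2\varepsilon(2\|V\|_Y + \varepsilon)$. Fix $\varepsilon$ so that this is at most $1/4$.

The inclusions $X^\star \subset L^2(\Sigma) \subset X$ each have norm at most $T^{1/2}$. Applying Theorem \ref{th:gain} to $V^\sharp S_zV^\sharp$, we obtain
\[
\|S_zV^\sharp S_zV^\sharp\|_{\mathcal{L}(X^\star)} \leq 6C_0TR \, \|V^\sharp\|_{L^\infty}^2 (\nu|z|)^{-1/2}.
\]
This is at most $1/4$ on $\Omega$ if $\Lambda$ is large. Then
\[
(\Id - S_zV)^{-1} = (\Id + S_zV)\sum_{k \geq 0} (S_zV)^{2k},
\]
and the series converges uniformly on $\Omega$.
\end{proof}

\section{Exponential decay at intermediate times}\label{sec:transference}

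Persistence of exponential decay is usually proved with truncated weights, as in \cite{KPV}. Here it follows by analytic continuation from the real axis.

\begin{proposition}\label{prop:transference}
Let $V$ be admissible and let $u$ be a solution. Suppose that $M_0(\nu_1)$ and $M_T(\nu_1)$ are finite for some $\nu_1 > 0$. Then $u_z \in X^\star$ and \eqref{id:representation} holds whenever $0 \leq \nu \leq \nu_1$.
\end{proposition}

\begin{proof}
Choose the splitting \eqref{id:splitting} so that $C_0\|V^\flat\|_Y \leq 1/2$. Call a function of $z$ \emph{regular} if it is continuous on the strip $\{0 \leq \nu \leq \nu_1\}$ and holomorphic in its interior.

By dominated convergence, $u_z(0)$ and $u_z(T)$ are regular with values in $L^2(\R^n)$. Since $V^\sharp$ is bounded and supported in a slab, $V^\sharp u_z$ is regular with values in $L^1L^2$. By Theorem \ref{th:Strichartz} and a uniformly convergent Neumann series,
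\[
v_z = (\Id - S_zV^\flat)^{-1} \big[ A_z^- u_z(0) + A_z^+ u_z(T) + S_z(V^\sharp u_z) \big]
\]
is regular with values in $X^\star$.

For real $z$, the identity \eqref{id:representation} says that $v_z = u_z$. If $\phi \in C_c^\infty(\Sigma)$, the scalar function $z \mapsto \int_\Sigma (v_z - u_z)\phi$ is therefore regular and vanishes on the real axis. By the reflection principle it vanishes on the whole strip. Hence $u_z = v_z \in X^\star$, and the definition of $v_z$ becomes \eqref{id:representation}.
\end{proof}

\section{Proofs of Theorems \ref{th:Beurling}, \ref{th:Morgan} and \ref{th:support}}\label{sec:proofs}

Replacing $u$ by $u(2Tt,(2T)^{1/2}x)$, we may assume that $2T = 1$. This change preserves admissibility, the number $\kappa$ and the product $2T\alpha\beta$.

We argue by contradiction, and suppose throughout that $u \neq 0$. Then $u(t) \neq 0$ for every $t \in [0,T]$. Indeed, by \eqref{id:splitting} the norm of $V$ in $Y$ is small on all sufficiently short time intervals. On such intervals, Duhamel's formula and the Strichartz inequalities give uniqueness both forwards and backwards.

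All three proofs use the following form of Carleman's inequality in a sector. We prove it at the end of the section.

\begin{lemma}\label{lem:sector}
Let $\Gamma \not\equiv 0$ be continuous on $\{\Im w \geq 0\}$ and holomorphic in the interior. Let $\rho \geq 1$, and let $N$ and $D$ be non-negative continuous functions on $[0,\infty)$. Assume that
\[
\log|\Gamma(w)| \leq C + N(|w|), \qquad \log|\Gamma(s)\Gamma(e^{i\pi/\rho}s)| \leq C - D(s)
\]
for $\Im w \geq 0$ and $s \geq 0$. Then there is a constant $C'$ such that, for all large $R$,
\[
\int_1^{R/2} \frac{D(s)}{s^{\rho+1}} \, \dd s \leq C' + 16\frac{N(R)}{R^\rho}.
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{th:support}]
We have $M_0(\nu) \leq e^{R\nu}\|u(0)\|_{L^2}$ and $M_T(\delta) < \infty$. Let $F$ be given by Theorem \ref{th:F}, and put $G(z) = e^{iRz}F(z)$. Then $G$ is bounded on $\Omega$, and $|G(\lambda + i\delta)| \leq Ce^{-\delta\lambda}$ whenever $\lambda + i\delta \in \Omega$.

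If $\lambda_1 > \Lambda/\delta$, the quadrant $\{\lambda \geq \lambda_1, \ \nu \geq \delta\}$ lies in $\Omega$. There the function $e^{\delta z}G(z)$ has exponential type, and it is bounded on both sides of the quadrant. By the Phragm\'en--Lindel\"of principle it is bounded in the whole quadrant.

Fix $\nu_0 > \max(\delta,\Lambda^{1/2})$. The function $w \mapsto G(w + i\nu_0)$ is bounded on the closed upper half-plane, and it is $O(e^{-\delta s})$ at $w = s \geq 0$. It is not identically zero, since $\Omega$ is connected. Lemma \ref{lem:sector}, with $\rho = 1$, $N = 0$ and $D(s) = \delta s$, implies that $\int_1^\infty \dd s/s$ is finite. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:Morgan}]
By Young's inequality,
\[
M_0(\nu) \leq Ce^{(\nu/\alpha)^p/p}, \qquad M_T(\nu) \leq Ce^{(\nu/\beta)^{p'}/p'} \qquad \forall \nu \geq 0.
\]
Let $\Gamma$ be given by Corollary \ref{cor:Gamma}. By \eqref{in:Gamma_up} and \eqref{in:Gamma_strip}, $\log|\Gamma(w)| \leq C(1 + |w|^p)$.

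For large $s$, use \eqref{in:Gamma_axis} with $\nu = \beta^p s^{p-1}$, and use \eqref{in:Gamma_up} at the point $e^{i\pi/p}s$. This gives
\[
\log|\Gamma(s)| \leq C - \frac{(\beta s)^p}{p}, \qquad \log|\Gamma(e^{i\pi/p}s)| \leq C + \frac{1}{p}\Big( \frac{s\sin(\pi/p)}{\alpha} \Big)^p.
\]
By continuity, these bounds hold for all $s \geq 0$ with a larger $C$. Since $\alpha\beta > \sin(\pi/p)$, Lemma \ref{lem:sector} applies with $\rho = p$, $N(s) = Cs^p$ and $D(s) = cs^p$ for some $c > 0$. It implies that $c\log(R/2)$ stays bounded as $R \to \infty$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:Beurling}]
For $\nu \geq 0$ define
\[
\varphi(\nu) = \log\frac{\|e^{\nu|x_n|}u(0)\|_{L^2}}{\|u(0)\|_{L^2}}, \qquad \psi(\nu) = \log\frac{\|e^{\nu|x_n|}u(T)\|_{L^2}}{\|u(T)\|_{L^2}}.
\]
These functions are convex and non-decreasing, take values in $[0,\infty]$, and vanish at $0$. By Tonelli's theorem, the hypothesis says that
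\begin{equation}\label{cond:symmetric}
e^{\varphi(\kappa|x_n|)}u(T) \in L^2(\R^n), \qquad e^{\psi(\kappa|x_n|)}u(0) \in L^2(\R^n).
\end{equation}
In particular, $\varphi$ and $\psi$ are finite near $0$.

If $u(0)$ or $u(T)$ is supported in a slab $\{|x_n| \leq R\}$, then Theorem \ref{th:support}, or its time reversal, gives $u = 0$. So neither of them is. It follows from \eqref{cond:symmetric} that $\varphi$ and $\psi$ are finite everywhere. It also follows that $\varphi(\nu)/\nu$ and $\psi(\nu)/\nu$ tend to infinity. The first condition in \eqref{cond:symmetric} gives
\begin{equation}\label{in:Legendre}
\psi(\nu) \leq C + \sup_{y \geq 0} \big( \nu y - \varphi(\kappa y) \big).
\end{equation}

Let $\Gamma$ be given by Corollary \ref{cor:Gamma}. Since $\varphi$ is superlinear, \eqref{in:Gamma_up} and \eqref{in:Gamma_strip} show that
\[
\log|\Gamma(w)| \leq C + \varphi(|w|) \qquad \text{for } \Im w \geq 0.
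\]
For large $s$ take $\nu = \kappa\varphi'(\kappa s)$, which is at least $\nu_0$. By convexity, the supremum in \eqref{in:Legendre} is attained at $y = s$. Since $M_T(\nu) \leq Ce^{\psi(\nu)}$, the bound \eqref{in:Gamma_axis} gives
\[
\log|\Gamma(s)| \leq C - \varphi(\kappa s) \leq C - \kappa\varphi(s).
\]
The last step uses convexity and $\varphi(0) = 0$. By continuity this holds for all $s \geq 0$, with a larger $C$.

Lemma \ref{lem:sector} now applies for every $\rho \in [1,2]$, with $N = \varphi$ and $D = (\kappa - 1)\varphi$. Writing $I_\rho(R) = \int_1^R \varphi(s)s^{-\rho-1} \, \dd s$, we obtain for large $R$
\begin{equation}\label{in:bootstrap}
(\kappa - 1)I_\rho(R/2) \leq C_\rho + 16\varphi(R)R^{-\rho}.
\end{equation}

Define $\epsilon > 0$ by $4^\epsilon = 1 + (\kappa - 1)/256$. We claim that, for $\rho \in [1,2]$,
\begin{equation}\label{imp:growth}
\varphi(R) \gtrsim R^\rho \text{ for large } R \quad \Longrightarrow \quad \varphi(R) \gtrsim R^{\rho+\epsilon} \text{ for large } R.
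\end{equation}
The assumption on the left makes $I_\rho(R)$ tend to infinity, so the constant $C_\rho$ in \eqref{in:bootstrap} can be absorbed. As $\varphi$ is non-decreasing and $2^{\rho+1} \leq 8$, we get for large $R$
\begin{equation}\label{in:absorbed}
(\kappa - 1)I_\rho(R/2) \leq 32\varphi(R)R^{-\rho} \leq 256\big( I_\rho(2R) - I_\rho(R) \big).
\end{equation}
Thus $I_\rho(2R) \geq 4^\epsilon I_\rho(R/2)$, and iteration gives $I_\rho(R) \gtrsim R^\epsilon$. The first inequality in \eqref{in:absorbed} then proves \eqref{imp:growth}.

The left side of \eqref{imp:growth} holds for $\rho = 1$. After finitely many steps we find $\rho > 2$ such that $\varphi(R) \gtrsim R^\rho$ for large $R$. The hypothesis is invariant under time reversal, so also $\psi(R) \gtrsim R^\rho$. However, \eqref{in:Legendre} and the lower bound for $\varphi$ give $\psi(R) \lesssim R^{\rho/(\rho-1)}$ for large $R$. This is a contradiction, because $\rho/(\rho - 1) < 2 < \rho$.
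\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:sector}]
We may assume $C \geq 0$. Put $h(w) = \Gamma(w^{1/\rho})$ for $\Im w \geq 0$, and choose $\tau > 0$ with $h(i\tau) \neq 0$. Let $L = R^\rho > 2\tau$.

Consider the harmonic measure at $i\tau$ of the half-disc $\{|w| < L, \ \Im w > 0\}$. On the diameter it has the even, non-negative density
\[
k(y) = \frac{\tau}{\pi}\Big( \frac{1}{y^2 + \tau^2} - \frac{L^2}{L^4 + y^2\tau^2} \Big).
\]
The arc has measure $\frac{4}{\pi}\arctan(\tau/L)$, which is at most $\min(1, 4\tau/(\pi L))$. Since $\log|h|$ is subharmonic,
\[
\log|h(i\tau)| \leq 2C - \int_0^L D(y^{1/\rho})k(y) \, \dd y + \frac{4\tau}{\pi L}N(R).
\]
For $\tau \leq y \leq L/2$ we have $k(y) \geq \tau/(4\pi y^2)$. Therefore
\[
\int_\tau^{L/2} \frac{D(y^{1/\rho})}{y^2} \, \dd y \leq \frac{4\pi}{\tau}\big( 2C - \log|h(i\tau)| \big) + 16\frac{N(R)}{R^\rho}.
\]
The substitution $y = s^\rho$ finishes the proof, since $\rho \geq 1$ and $(L/2)^{1/\rho} \geq R/2$.
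\end{proof}

\section{Differences with the free evolution}\label{sec:examples}

For $V = 0$, Morgan's constant uses the decay of the final state on both sides of the origin. A localized potential removes the link between the two sides. To show this, we take a free wave that decays at the critical rates on a half-line and use it as the exterior part of a radial solution.

We now prove Theorem \ref{th:optimality}. By scaling, and after increasing $\beta$, we may assume that $2T = 1$ and $\alpha\beta = \sin\theta_0$, where $\theta_0 = \pi/p$.

\subsection{A free wave that decays on a half-line}
We start with the inequality
\begin{equation}\label{in:sines}
-\sin^{p-1}\theta_0 \, \sin(p\theta + \theta_0) \leq \sin^p\theta \qquad \forall \theta \in [0,\pi].
\end{equation}
Since $0 < p\theta + \theta_0 < 3\pi$, the left side is positive only if $\vartheta = p\theta + \theta_0 - \pi$ lies in $(0,\pi)$. In that case it equals $\sin^{p-1}\theta_0\sin\vartheta$, and $\theta = \vartheta/p + (1 - 1/p)\theta_0$. So \eqref{in:sines} follows from the concavity of $\log\sin$ on $(0,\pi)$.

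For $w \neq 0$ with $\arg w \in [0,\pi]$, define
\[
H(w) = \exp\Big( \frac{i\sin^{p-1}\theta_0}{p\alpha^p} e^{i\theta_0}w^p - (-iw)^{1/2} - (-iw)^{-1/2} \Big),
\]
with principal square roots, and let $H(0) = 0$. By \eqref{in:sines},
\[
\log|H(w)| \leq \frac{(\Im w/\alpha)^p}{p} - \frac{|w|^{1/2} + |w|^{-1/2}}{\sqrt{2}}.
\]
On the positive axis, a direct evaluation gives
\begin{equation}\label{in:H_axis}
|H(y)| \leq e^{-(\beta y)^p/p - (y/2)^{1/2}} \qquad \forall y > 0.
\end{equation}
The restriction of $H$ to $\R$ is a Schwartz function, which is flat at $0$. Write $H|_\R = \widehat{f}$, with the unitary Fourier transform.

For $x > 0$, move the line of integration in the inversion formula to $\Im w = \nu$, where $\nu = \alpha^{p'}x^{p'-1}$. For some $c > 0$ we obtain
\begin{equation}\label{in:f}
|f(x)| \leq Ce^{(\nu/\alpha)^p/p - \nu x - c\nu^{1/2}} = Ce^{-(\alpha x)^{p'}/p' - c\nu^{1/2}}.
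\end{equation}

Let $v$ be the free solution on $\R$ with $v(0,x) = e^{-ix^2/2}f(x)$. It is smooth in time with values in the Schwartz class, and $|v(T,y)| = |H(y)|$ because $2T = 1$. By \eqref{in:H_axis} and \eqref{in:f},
\begin{equation}\label{in:half_line}
\int_0^\infty \Big( e^{2(\alpha x)^{p'}/p'}|v(0,x)|^2 + e^{2(\beta x)^p/p}|v(T,x)|^2 \Big) \, \dd x < \infty.
\end{equation}

We can also arrange that $v(t,1) \neq 0$ for all $t \in [0,T]$. By Theorem \ref{th:support} and its time reversal, $v(t,\cdot)$ does not vanish identically on $[1,\infty)$ for any $t$. By compactness, there are $s_1,\dots,s_m \geq 0$ such that the vector $(v(t,1+s_j))_j \in \C^m$ is non-zero for every $t \in [0,T]$.

Consider the coefficients $(c_j) \in \C^m$ for which $\sum_j c_j v(t,1+s_j) = 0$ at some $t$. They form a smooth one-parameter family of subspaces of real codimension two, and hence a null set. Choose $(c_j)$ outside this set, and replace $v$ by $\sum_j c_j v(t,x+s_j)$. Since $s_j \geq 0$, the property \eqref{in:half_line} is preserved.

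\subsection{Extension with a real potential}
Choose $\delta \in (0,1)$ so that $v$ has no zeros on $[0,T] \times [1-\delta,1+\delta]$. For $x \in \R^n$ with $s = |x| \geq 1$, set
\[
u(t,x) = s^{-(n-1)/2}v(t,s).
\]
In this region $u$ solves \eqref{eq:Schrodinger} with the real potential $-(n-1)(n-3)/(4s^2)$. Integrating the local conservation of mass from $s$ to infinity gives
\begin{equation}\label{id:flux}
2s^{n-1}\Im(\overline{u}\,\partial_s u) = \int_s^\infty \partial_t|u(t,y)|^2 \, y^{n-1} \, \dd y \qquad \text{for } s \geq 1.
\end{equation}
Here and below, radial functions are written as functions of the radius.

Extend $|u|^2$ to a smooth radial function $\varrho$ on $[0,T] \times \R^n$ that is positive for $|x| \leq 1 + \delta$. We may assume that $\int_{\R^n}\varrho(t)$ is constant. To achieve this, add $m(t)\chi(x)$ to $\varrho$, where $\chi \geq 0$ is a radial bump function supported in the open unit ball and $m \geq 0$ is a suitable smooth function.

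On $[0,T] \times \{|x| \leq 1 + \delta\}$, define a real radial phase $\Theta$ by
\begin{equation}\label{id:phase}
2s^{n-1}\varrho \, \partial_s\Theta = -\int_0^s \partial_t\varrho(t,y) \, y^{n-1} \, \dd y,
\end{equation}
taking for $\Theta(t,1)$ a smooth choice of the argument of $v(t,1)$. The gradient of $\Theta$ is $x$ times a smooth function, so $\Theta$ is smooth at the origin.

Since the total mass is constant, the right sides of \eqref{id:flux} and \eqref{id:phase} agree for $1 \leq s \leq 1 + \delta$. Hence $u = \varrho^{1/2}e^{i\Theta}$ on that shell. The same formula extends $u$ smoothly to the ball $\{|x| \leq 1 + \delta\}$, where it has no zeros.

In the ball we set $V = (i\partial_t u + \Delta u)/u$. This function is smooth, and it agrees with the exterior potential on the shell. It is real, because \eqref{id:phase} gives
\[
2\varrho \, \Im V = \partial_t\varrho + 2\nabla \cdot (\varrho\nabla\Theta) = 0.
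\]
Finally, \eqref{cond:Morgan_isotropic} follows from \eqref{in:half_line} in polar coordinates. This proves Theorem \ref{th:optimality}. \qed

\end{document}
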